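\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\PPP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\capa}{Cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A sharp threshold for recovering a set\\ from its loop decoration in three dimensions}
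\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Decorate a closed set $K$ in three dimensions by adding the loops that hit it in a Brownian loop soup of intensity $\lambda$. We prove that for $\lambda>1$ the decorated set almost surely determines $K$, whatever $K$ is, and that this fails for every $\lambda\in(0,1]$. In particular, the uniqueness theorem behind generalized conformal restriction holds in three dimensions for $c=-2\lambda<-2$, where even uniqueness in law was open. Our method (the resonance test) compares a singularity of order $\lambda$ in the Laplace transform of the occupation time with the simple pole produced by one Brownian path.
\end{abstract}

\section{Introduction}

\subsection{Background}

Take a closed subset $K$ of a domain and add every loop that hits $K$ in an independent Brownian loop soup~\cite{LW} of intensity $\lambda$. This \emph{loop decoration} goes back to Lawler, Schramm and Werner~\cite{LSW}. They showed that it turns $\SLE_\kappa$ with $\kappa<8/3$ into a conformal restriction hull when $\lambda=-c/2$, where $c$ is the central charge. Werner~\cite[Section 8.3]{Werner} asked whether the law of the decorated hull determines the law of the original one.

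In the plane this question now has an answer. Cai~\cite{Cai} treated $\lambda\le1$, both for hulls and for connected sets, by the Green's function test. Xie~\cite{Xie} treated hulls for all $\lambda>0$ by the SLE arc test, and deduced the uniqueness of generalized restriction measures for all $c\le1$. Related uniqueness theorems were proved by Baverez and Jego~\cite{BJ} and by Cai and Gao~\cite{CG}.

In three dimensions there is no SLE, and decoration has become a way to characterize random curves. Sapozhnikov and Shiraishi~\cite{SS} proved that decorating the scaling limit of loop-erased random walk at intensity $1$ gives a Brownian trace. Cai, Li and Shiraishi~\cite{CLS}, and then the same authors with Croydon~\cite{CCLS}, showed that this property characterizes the limit, and derived its inversion invariance and universality. For each $\lambda\le1$ they also constructed and characterized the \emph{Brownian loop-catcher}, a random set whose decoration at intensity $\lambda$ is a Brownian trace.

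The Green's function test uses loop-catchers as probes, so it stops at $\lambda=1$. The SLE arc test is planar. Xie asks for a higher-dimensional analogue in~\cite[Section 1.3]{Xie}, and to our knowledge no uniqueness result was available in three dimensions for $\lambda>1$. Moreover, all the results above concern laws. We show that for $\lambda>1$ a single sample of the decorated set determines $K$, and that $\lambda=1$ is the exact threshold for this property.

\subsection{Main results}

Let $W$ be Brownian motion in $\R^3$ with generator $\frac12\Delta$, heat kernel $p_t$ and bridge laws $\P^t_{x,y}$. The Brownian loop measure $\mu$ is the image of
\[
\int_{\R^3}dx\int_0^\infty\frac{dt}{t}\,p_t(x,x)\,\P^t_{x,x}
\]
on unrooted loops. This is the normalization of~\cite{CLS}. For an open set $D\subset\R^3$, let $\mu_D$ be its restriction to loops in $D$. Let $\cF(D)$ be the space of relatively closed subsets of $D$, with the $\sigma$-algebra generated by the events $\{K\cap A=\emptyset\}$ for compact $A\subset D$. Given a Poisson process $\mathcal L$ with intensity $\lambda\mu_D$, set
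\[
L_\lambda(K):=K\cup\bigcup_{\ell\in\mathcal L,\ \ell\cap K\ne\emptyset}\ell .
\]
The loops of diameter at least $\varepsilon$ that meet a given compact set have finite $\mu$-mass, so $L_\lambda(K)\in\cF(D)$ almost surely. We observe $L_\lambda(K)$ only as a set: the individual loops are not given.

\begin{theorem}\label{thm-main}
Let $D\subset\R^3$ be open. There is a measurable map $\cR:\cF(D)\to\cF(D)$ such that, for every $\lambda>1$ and every $K\in\cF(D)$,
\[
\cR(L_\lambda(K))=K\qquad\text{almost surely.}
\]
The map does not depend on $\lambda$. It is also local: for open $O\subset D$, the set $\cR(L)\cap O$ depends only on $L\cap O$.
\end{theorem}

No connectedness, regularity or dimension assumption is made on $K$. By Fubini's theorem, the conclusion also holds for any random $K$ independent of the soup.

The condition $\lambda>1$ is sharp. Let $D$ be the unit ball and $\lambda\in(0,1]$. By~\cite[Theorem B]{CCLS}, there is a random compact connected set in $\overline D$, containing $0$ and meeting $\partial D$, whose decoration has the law of the trace of $W$ run from $0$ until it leaves $D$. Let $K_\lambda\in\cF(D)$ be the part of this loop-catcher inside $D$.

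\begin{theorem}\label{thm-sharp}
For $\lambda\in(0,1]$, the set $K_\lambda$ is not almost surely equal to a measurable function of $L_\lambda(K_\lambda)$. In particular, the conclusion of Theorem~\ref{thm-main} fails for every $\lambda\in(0,1]$.
\end{theorem}

Theorem~\ref{thm-main} gives a three-dimensional counterpart of~\cite[Theorem 1.1]{Xie} in the range $c<-2$. Write $m_D(K,A)$ for the $\mu_D$-mass of the loops that meet both $K$ and $A$.

\begin{corollary}
Let $D\subset\R^3$ be open and $c<-2$. If two probability measures $\PPP_1,\PPP_2$ on $\cF(D)$ satisfy
\[
\E_{\PPP_1}\big[\1_{\{K\cap A=\emptyset\}}e^{\frac c2m_D(K,A)}\big]=\E_{\PPP_2}\big[\1_{\{K\cap A=\emptyset\}}e^{\frac c2m_D(K,A)}\big]
\]
for all compact $A\subset D$, then $\PPP_1=\PPP_2$. More generally, decoration at intensity $\lambda>1$ preserves the total variation distance between laws on $\cF(D)$.
\end{corollary}
\begin{proof}
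Decoration and $\cR$ both contract total variation, and by Theorem~\ref{thm-main} their composition is the identity on laws. For $\lambda=-c/2$, the displayed expectations are the probabilities that $L_\lambda(K)$ avoids $A$. These determine the law of $L_\lambda(K)$.
\end{proof}

Let us explain where the threshold comes from. A Hausdorff measure recovers from $L_\lambda(K)$ the total occupation measure $\rho$ of the added loops. For a small ball $B$, with Green's functions viewed as operators on $L^2(B)$,
\begin{equation}\label{eq-explain}
\E\big[e^{w\rho(B)}\big]=\det\big((1-wG_D)^{-1}(1-wG_{D\setminus K})\big)^{\lambda}.
\end{equation}
If $K$ has capacity near $B$, this blows up with order $\lambda$ as $w$ approaches the resonance $1/\|G_D\|$. A single Brownian path gives a simple pole.

At radius $1/N$, about $N^2$ balls meet the decorated set, and most of them see one Brownian path. We sum a truncation of $e^{w\rho(B)}$ over the balls and subtract a linear term that cancels the contribution of such paths. The remainder has fluctuations of order $N$, up to logarithms. For $\lambda>1$, a regular set $K$ of dimension $s\in(1,2)$ shifts its mean by $N^s$. A nonpolar set has dimension at least $1$, so the noise level matches the polarity threshold. We call this \textbf{the resonance test}.

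For arbitrary $K$ two further problems arise. Very small loops may imitate the occupation measure of a Brownian path at scale $1/N$; Section~\ref{sec-thick} excludes this by a choice of scales and a capacity inequality. Also, a barely nonpolar set may be hidden by the noise; Section~\ref{sec-thin} detects such sets by a different test.

\subsection{Discussions and outlooks}

Dimension three is the only difficult dimension above two. In dimension at least four, Brownian loops are polar. Let $K'$ be the set of points all of whose neighborhoods meet $K$ in a nonpolar set. The same operation applied to $L_\lambda(K)$ then gives $K'$. Since $K\setminus K'$ is polar,
\[
\P[L_\lambda(K)\cap A=\emptyset\mid K']=\P[K\cap A=\emptyset\mid K']\,e^{-\lambda m_D(K',A)},
\]
and the loop mass is finite when $K'\cap A=\emptyset$. So the law of $K$ is determined for every $\lambda>0$.

Several of our tools are classical. Formulas such as~\eqref{eq-explain} belong to Le Jan's theory of Markov loops~\cite{LeJan}. The martingale decomposition in Lemma~\ref{lem-path} is in the spirit of work on self-intersections and the Wiener sausage in $\R^3$~\cite{Yor,LeGall}. Section~\ref{sec-thin} is related to the self-improvement of capacity density conditions~\cite{Lewis}. The exchange of arcs in Section~\ref{sec-sharp} is a rewiring of the kind used in~\cite{Werner-Markov,LQW}.

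We mention two questions that are not addressed here.
\begin{itemize}
\item Our proof uses transience, and gives no result in the plane. Is $\SLE_\kappa$ a measurable function of its full decorated trace when $\kappa<2$?
\item Theorem~\ref{thm-sharp} concerns the Brownian trace, not the parametrized path. It would be interesting to describe the conditional law of $K_\lambda$ given the trace.
\end{itemize}

\section{Occupation statistics: a toolbox}\label{sec-toolbox}

\subsection{Setting and statements}

Write $p^D_t$ and $G_D$ for the killed heat kernel and Green's function, and $G(x,y)=1/(2\pi|x-y|)$. Let $B_x$ be the open unit ball around $x$, and put $\jb{y}=1+|y|$. For a loop $\ell$, we write $|\ell|$ for its duration and $\ell(\cdot)$ for its occupation measure.

In this section we fix $\lambda>0$, a \emph{bounded} open set $D$ and $K\in\cF(D)$. Let $\mu_K:=\mu_D-\mu_{D\setminus K}$, and let $\rho:=\sum\ell(\cdot)$, where the sum is over the loops of $\mathcal L$ that hit $K$. Define
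\[
\delta(y,y'):=\int_0^\infty\big(p_t^D-p_t^{D\setminus K}\big)(y,y')\,dt .
\]
Thus $\delta=G_D-G_{D\setminus K}$ off the diagonal, and $\delta(y,y)=\infty$ for $y\in K$. Let $\xi$ be the first point of $K$ visited by $W$ before it leaves $D$; functions of $\xi$ are taken to be zero if there is no such point. For $y,y'\in D\setminus K$,
\begin{equation}\label{eq-delta}
\delta(y,y')=\E_y[G_D(\xi,y')].
\end{equation}
On $(D\setminus K)^2$ the kernel $\delta$ is continuous and nonnegative. It is positive semidefinite by the monotonicity of Green's operators in the domain. We use the standard moment formulas~\cite{LeJan,LMR}
\begin{equation}\label{eq-moments}
\begin{gathered}
\mu_K[\ell(f)]=\int f(y)\delta(y,y)\,dy,\qquad
\mu_K[\ell(f)\ell(g)]=\iint f(y)g(y')\big(G_D^2-G_{D\setminus K}^2\big)(y,y')\,dy\,dy',\\
\mu_K[\ell(B)^k]=(k-1)!\,\tr\big(G_D^k-G_{D\setminus K}^k\big),\qquad k\ge2 .
\end{gathered}
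\end{equation}
In the first line the squares are pointwise. In the second, $B$ is a ball and the powers are those of operators on $L^2(B)$.

We also fix a ball $O\Subset D$ and assume throughout this section that
\begin{equation}\label{eq-integrable}
y\mapsto\delta(y,y)\text{ is locally integrable on }O.
\end{equation}
In particular, $K\cap O$ is Lebesgue null.

\medskip\noindent\textbf{Test functions.}
Let $\tau$ be the total time that $W$ spends in $B_0$, and let $1/w_c$ be the norm of $G$ on $L^2(B_0)$. Fix a smooth $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
\psi_w(s):=e^{ws}-1,\qquad \psi_{w,n}(s):=\psi_w(s)\theta(s-n).
\]
Let $\Psi$ be the countable family consisting of $s^2/2$, the $\psi_w$ with rational $w<0$, and the $\psi_{w,n}$ with rational $w\in(0,w_c)$ and integer $n\ge1$. Each $\psi\in\Psi$ vanishes at $0$ and has a bounded second derivative on $[0,\infty)$. Its \emph{compensator} is the bounded function
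\[
v_\psi(y):=\1_{B_0}(y)\,\E_y[\psi'(\tau)].
\]

\medskip\noindent\textbf{The statistic.}
For a ball $U=B(x_0,a)\Subset O$, let $\chi_U(x):=(1-|x-x_0|/a)_+$. Let $j$ be large, $N:=2^j$ and $\chi:=\chi_U(\cdot/N)$. For a measure $m$ that is finite near the support of $\chi$, put
\[
Z^\psi(m):=\int\chi(x)\Big[\psi\big(m(B_x)\big)-m\big(v_\psi(\cdot-x)\big)\Big]dx .
\]
Our statistic is
\begin{equation}\label{eq-Z}
Z_j(U,\psi):=Z^\psi\big(N^2\rho(\cdot/N)\big).
\end{equation}

For the rest of this section we dilate space by $N$ and time by $N^2$, keeping the names $D,K,\delta,\mu_K,\rho$ for the dilated objects. Implicit constants may depend on $\lambda,\psi$ and the undilated $D,K,O,U$, but not on $j$ or $x$. For $x\in NU$ define
\begin{align*}
q(x)&:=\int_{B_x}\delta(y,y)\,dy,& p(x)&:=\iint_{B_x^2}\delta(y,y')\,dy\,dy',\\
h(x)&:=\iint_{B_x^2}G(y,y')\,\widetilde\delta(y,y')\,dy\,dy',&
\cE(x)&:=\iint_{B_x^2}G(y,y')\,\delta(y,y)\delta(y',y')\,dy\,dy',
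\end{align*}
where $\widetilde\delta(y,y'):=\delta(y,y)+\delta(y',y')-2\delta(y,y')\ge0$. Thus $\lambda q(x)$ is the mean occupation of $B_x$, while $p(x)$ measures how visible $K$ is from $B_x$. Positive semidefiniteness, the bound $\delta\le G$ and~\eqref{eq-integrable} give
\begin{equation}\label{eq-basic}
p\lesssim\min(1,q),\qquad h\lesssim q,\qquad \int_{NU}q(x)\,dx\lesssim N^2 .
\end{equation}
Finally, set
\[
Y_j=Y_j(U):=\int\chi q^2,\qquad b_\psi(x):=\E\Big[\psi\big(\rho(B_x)\big)-\rho\big(v_\psi(\cdot-x)\big)\Big],
\]
so that $\E Z_j(U,\psi)=\int\chi b_\psi$.

\begin{proposition}\label{prop-var}
For every $\psi\in\Psi$, we have $\Var Z_j(U,\psi)\lesssim N^2j^5+NY_j$.
\end{proposition}

\begin{proposition}\label{prop-mean}
The following hold for all large $j$, uniformly in $x\in NU$.
\begin{enumerate}
\item[(a)] For every $\psi\in\Psi$, if $q\le1$ then $|b_\psi|\lesssim q^2+h+q/N$.
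\item[(b)] For $\psi(s)=s^2/2$, we have $2b_\psi\ge\lambda(\lambda-1)q^2-\lambda h-Cq/N$.
\item[(c)] There are $\psi\in\Psi$ and $c_0>0$ such that $b_\psi\le C\min(q,q^2)-c_0h+Cq/N$.
\item[(d)] Let $\lambda>1$. There is $C_0=C_0(\lambda)$ such that for all $A,M\ge1$ one can find $\psi\in\Psi$ and $t>0$ with
\[
t^{-1}b_\psi\ge A\,p^2\1_{\{q\le M\}}-C_0(q^2+h)-Cq/N .
\]
The constant $C$ may depend on $A$ and $M$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem-capacity}
Uniformly in $x\in NU$, we have $q^2\lesssim p\,(\cE+q)$.
\end{lemma}

\subsection{Fluctuations}

We begin with one Brownian path.

\begin{lemma}\label{lem-path}
Let $m_t$ be the occupation measure of $W[0,t]$. For $\psi\in\Psi$, $t>0$, $k\ge2$ and any starting point,
\[
\|Z^\psi(m_t)\|_{L^k}\le C_\psi\,k^{3/2}\sqrt t\,\log(2+t).
\]
\end{lemma}
\begin{proof}
For $g\in C^1$ with $g(0)=0$ and $g'$ of at most linear growth, the chain rule and the Markov property give
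\[
\E_y[g(\tau)]=\int_{B_0}G(y,y')\,\E_{y'}[g'(\tau)]\,dy' .
\]
In particular $\E_y\psi(\tau)=Gv_\psi(y)$. Put $F(s,y):=\E_y[\psi(s+\tau)-\psi(s)-\psi(\tau)]$. Since $\psi''$ is bounded, the same formula shows that $F(s,\cdot)$ is the potential of a function bounded in absolute value by $Cs\1_{B_0}$. Hence
\begin{equation}\label{eq-F}
|F(s,y)|\lesssim s\jb{y}^{-1},\qquad|\nabla_yF(s,y)|\lesssim s\jb{y}^{-2}.
\end{equation}

Fix $x$ and let $A^x_t:=m_t(B_x)$. Both $\E[\psi(A^x_\infty)\mid W_u,\,u\le t]$ and $Gv_\psi(W_t-x)+m_t(v_\psi(\cdot-x))$ are martingales. Their difference is the left side of
\[
F(A_t^x,W_t-x)+\psi(A_t^x)-m_t\big(v_\psi(\cdot-x)\big)=\int_0^t\nabla_yF(A^x_u,W_u-x)\cdot dW_u .
\]
The equality is It\^o's formula, which applies after mollification because $F$ is $C^1$ with locally bounded Laplacian in $y$. Integrating against $\chi(x)dx$ and using~\eqref{eq-F}, we obtain $Z^\psi(m_t)=\int_0^tH_u\cdot dW_u+J_t$, where
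\[
|H_u|\lesssim\int_0^u\jb{W_u-W_s}^{-2}ds,\qquad|J_t|\lesssim\int_0^t\jb{W_t-W_s}^{-1}ds .
\]
For $a\in\{1,2\}$ we have $\sup_y\E_y\jb{W_s}^{-a}\lesssim(1+s)^{-a/2}$. Time reversal and Kac's moment formula therefore give $\|H_u\|_{L^k}\lesssim k\log(2+u)$ and $\|J_t\|_{L^k}\lesssim k\sqrt t$. We conclude by the Burkholder--Davis--Gundy inequality, whose constant for continuous martingales is $O(\sqrt k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-var}]
Put $I(m,m'):=\int\chi(x)m(B_x)m'(B_x)\,dx$. Since $\psi''$ is bounded,
\begin{equation}\label{eq-add}
|Z^\psi(m+m')-Z^\psi(m)-Z^\psi(m')|\lesssim I(m,m').
\end{equation}
For $\psi(s)=s^2/2$, the expression inside the absolute value equals $I(m,m')$. The variable $Z^\psi(\rho)$ has all moments by~\eqref{eq-moments}. The Poincar\'e inequality for Poisson processes~\cite[Theorem 18.7]{LP} gives
\begin{equation}\label{eq-poincare}
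\Var Z^\psi(\rho)\le\lambda\int\E\big[(Z^\psi(\rho+\ell)-Z^\psi(\rho))^2\big]\mu_K(d\ell)
\lesssim\mu_K\big[Z^\psi(\ell)^2\big]+\int\E\big[I(\rho,\ell)^2\big]\mu_K(d\ell).
\end{equation}

\emph{The first term.} Choose a ball $U'$ with $U\Subset U'\Subset O$. Only loops that meet $NU'$ contribute. For $t\in2^{\mathbb Z}$, let $M_t$ be the $\mu_K$-mass of those with $|\ell|\in[t,2t)$. We have
\[
\sum_t tM_t\lesssim N^2 .
\]
Indeed, before dilation the small loops stay in a compact subset of $O$, where~\eqref{eq-integrable} applies. The others have finite mean total duration because $D$ is bounded. Boundedness also gives $M_t\lesssim e^{-t/(CN^2)}$ for $t\ge N^2$.

For $t\le1$ we have $|Z^\psi(\ell)|\lesssim t$, so these loops contribute $O(N^2)$. For $t\ge1$, root the loop and cut it into three pieces of equal duration. Any two pieces are cyclically consecutive. The rooted loop measure is invariant under cyclic shifts. At each fixed duration in $[t,2t)$, the marginal of $dy\,p_{|\ell|}(y,y)\P^{|\ell|}_{y,y}$ on the first two pieces, for loops in $D$, is at most $C\int_D\P_y\,dy$. Also $D$ has volume $O(N^3)$. Hence~\eqref{eq-add} and Lemma~\ref{lem-path}, applied to $\psi$ and to $s^2/2$, give
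\[
\mu_D\big[|Z^\psi(\ell)|^k;\ |\ell|\in[t,2t)\big]\le CN^3\big(Ck^{3/2}\sqrt t\log(2+t)\big)^k .
\]
Take $k=j$, so that $N^{1/k}=2$. By H\"older's inequality, the durations in $[t,2t)$ contribute at most
\[
CM_t^{1-2/j}j^3\,t\log^2(2+t).
\]
For $t\le N^3$ we use $M_t^{1-2/j}\lesssim M_t+N^{-10}$, and for $t>N^3$ we use the exponential bound. Summing gives $\mu_K[Z^\psi(\ell)^2]\lesssim N^2j^5$.

\emph{The second term.} Let $g(x,x'):=\mu_K[\ell(B_x)\ell(B_{x'})]$. The second term in~\eqref{eq-poincare} equals
\[
\iint\chi(x)\chi(x')\big(\lambda^2q(x)q(x')+\lambda g(x,x')\big)g(x,x')\,dx\,dx' .
\]
Pointwise, $G_D^2-G_{D\setminus K}^2\le\min(G^2,2G\delta)$ and $\delta(y,y')^2\le\delta(y,y)\delta(y',y')$. By~\eqref{eq-moments} and Cauchy--Schwarz,
\[
g(x,x')\lesssim\jb{x-x'}^{-2},\qquad g(x,x')\lesssim\jb{x-x'}^{-1}\sqrt{q(x)q(x')} .
\]
Since $\int_{NU}\jb{x-x'}^{-2}dx'\lesssim N$, the part containing $q(x)q(x')$ is $O(NY_j)$. Multiplying the two bounds gives $g^2\lesssim\jb{x-x'}^{-3}(q(x)+q(x'))$. By~\eqref{eq-basic}, the remaining part is $O(N^2j)$.
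\end{proof}

\subsection{The mean}

\begin{proof}[Proof of Proposition~\ref{prop-mean}]
Write $B=B_x$. All operators act on $L^2(B)$. As quadratic forms, $0\le G_{D\setminus K}\le G_D\le G\le1/w_c$. The kernel of $G-G_D$ is $O(1/N)$. By Mercer's theorem, $\delta$ is a positive operator of trace $q$.

\emph{Step 1: the quadratic function.} For $\psi(s)=s^2/2$ we have $v_\psi=G1$ on the ball. Thus~\eqref{eq-moments} gives
\[
2b_\psi=\lambda^2q^2-\lambda\tr(\delta^2)-\lambda h+O(q/N).
\]
Since $0\le\tr(\delta^2)\le q^2$, this proves (b), and also (a) for this $\psi$.

\emph{Step 2: exponentials.} Fix $w'\in(0,w_c)$ and let $w$ be complex with $\Re w\le w'$. Constants in this step may depend on $w'$. The resolvents
\[
S:=(1-wG_D)^{-1},\qquad S_K:=(1-wG_{D\setminus K})^{-1},\qquad S_0:=(1-wG)^{-1}
\]
have norm at most $(1-w'/w_c)^{-1}$. By Kac's formula, $v_{\psi_w}(\cdot-x)=wS_01$. Put
\[
\Phi(w):=\mu_K\big[e^{w\ell(B)}-1\big],\qquad\Lambda(w):=\tr(wS\delta),
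\]
so that $\E e^{w\rho(B)}=e^{\lambda\Phi(w)}$. Summing the series given by~\eqref{eq-moments} for $|w|<w_c$ and continuing analytically, we get
\begin{equation}\label{eq-det}
\Phi'(w)=\tr(S\delta S_K),\qquad e^{\Phi(w)}=\det(1+wS\delta).
\end{equation}
We also have $\Lambda'(w)=\tr(S\delta S)$ and $S-S_K=wS\delta S_K$. Hence $|\Phi|\lesssim|w|q$ and $|\Phi-\Lambda|\lesssim|w|^2q^2$. Since $\Re\Phi(w)\le\Phi(w')\lesssim q$, it follows that
\begin{equation}\label{eq-nonlinear}
|e^{\lambda\Phi}-1-\lambda\Lambda|\le C_M|w|^2q^2\qquad\text{if }q\le M .
\end{equation}

Next write $wS=w+w^2\Gamma_w$, where $\Gamma_w:=G_D+wG_DSG_D$. The functions $G(y,\cdot)$ are bounded in $L^2(B)$, and $G$ is bounded below on $B^2$. So $\Gamma_w$ has a symmetric kernel satisfying
\begin{equation}\label{eq-Gamma}
|\Gamma_w-G_D|\le C_1|w|\,\|S\|\,G\qquad\text{on }B^2,
\end{equation}
with an absolute constant $C_1$. By symmetry,
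\[
\Lambda-\int_B(wS1)(y)\,\delta(y,y)\,dy=-\frac{w^2}2\iint_{B^2}\Gamma_w\widetilde\delta .
\]
The identities $S-S_0=wS(G_D-G)S_0$ and $S=1+wG_DS$ give $\|wS1-wS_01\|_\infty\lesssim(1+|w|)^3/N$. We conclude that
\begin{equation}\label{eq-bw}
b_{\psi_w}=\big(e^{\lambda\Phi}-1-\lambda\Lambda\big)-\frac{\lambda w^2}2\iint_{B^2}\Gamma_w\widetilde\delta+O\big((1+|w|)^3q/N\big).
\end{equation}
In particular,
\begin{equation}\label{eq-bwbound}
|b_{\psi_w}|\le C_M(1+|w|)^3(q^2+h+q/N)\qquad\text{if }q\le M .
\end{equation}
This proves (a) for $\psi_w$.

For (c), fix a rational $w<0$ so close to $0$ that~\eqref{eq-Gamma} gives $\Gamma_w\ge G/2$ for large $N$. If $q\le1$, then (c) follows from~\eqref{eq-nonlinear} and~\eqref{eq-bw}. If $q>1$, it follows from $b_{\psi_w}\lesssim q$ and $h\lesssim q$.

\emph{Step 3: truncation.} Let $0<w<w'<w_c$ and $\eta_n:=\psi_w-\psi_{w,n}$. The functions $e^{-w's}\eta_n(s)$ tend to $0$ in the Schwartz space, and $\eta_n(0)=0$. By Fourier inversion,
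\[
\eta_n=\int_\R a_n(u)\,\psi_{w'+iu}\,du,\qquad\varepsilon_n:=\int|a_n(u)|(1+|u|)^3du\longrightarrow0 .
\]
Both $b_\psi$ and $v_\psi$ are linear in $\psi$, and Fubini's theorem applies because $\E e^{w'\rho(B)}$ and $\sup_y\E_ye^{w'\tau}$ are finite. Hence $\|v_{\eta_n}\|_\infty\to0$, and~\eqref{eq-bwbound} gives
\begin{equation}\label{eq-trunc}
|b_{\psi_{w,n}}-b_{\psi_w}|\le C_{M,w'}\,\varepsilon_n(q^2+h+q/N)\qquad\text{if }q\le M .
\end{equation}
This completes (a).

\emph{Step 4: resonance.} Let $\lambda>1$, let $w\in(w_c/2,w_c)$ be rational, and put $t:=(1-w/w_c)^{-1}$. In this step, the constants implicit in $\lesssim$ and $\gtrsim$ depend only on $\lambda$, and $N$ is large in terms of $w$.

Since $\|S\|,\|S_0\|\le t$, we have $\Gamma_w\lesssim tG$ and $\|v_{\psi_w}\|_\infty\lesssim t$. The operator $S=\sum_k w^kG_D^k$ preserves positivity, and $G_D\gtrsim1$ on $B^2$. Hence $\Gamma_w\gtrsim\langle1,S1\rangle$ on $B^2$. As $N\to\infty$, this inner product converges to $\langle1,S_01\rangle$. The latter is $\gtrsim t$, because the top eigenfunction of $G$ is positive. Therefore
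\[
\Lambda\ge w^2\iint_{B^2}\Gamma_w\,\delta\gtrsim tp .
\]

Both $wS$ and $\delta$ are positive operators, so~\eqref{eq-det} gives $e^\Phi\ge1+\Lambda$. Let $\beta:=\min(\lambda,2)>1$. Using $p\lesssim1$, we find
\[
e^{\lambda\Phi}-1-\lambda\Lambda\ \ge\ (1+\Lambda)^\lambda-1-\lambda\Lambda\ \gtrsim\ \min(\Lambda^2,\Lambda^\beta)\ \gtrsim\ t^\beta p^2 .
\]
Insert this in~\eqref{eq-bw}. Choose $w$ so close to $w_c$ that the coefficient of $p^2$ is at least $At$. Then choose $n$ so large that $C_{M,w'}\varepsilon_n\le1$ in~\eqref{eq-trunc} and $\|v_{\eta_n}\|_\infty\le1$. This proves (d) for $\psi=\psi_{w,n}$ on $\{q\le M\}$. On $\{q>M\}$, we use $\psi\ge0$ to get $-b_\psi\le\lambda\|v_\psi\|_\infty q\lesssim tq^2$.
\end{proof}

\subsection{The capacity inequality}

\begin{proof}[Proof of Lemma~\ref{lem-capacity}]
Write $B=B_x$, $2B=B(x,2)$ and $u(z):=\int_BG_D(z,y)\,dy$. Define measures on $K$ by
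\[
\pi(dz):=\int_B\P_y[\xi\in dz]\,dy,\qquad\sigma(dz):=\1_{2B}(z)\int_BG_D(y,z)\,\P_y[\xi\in dz]\,dy .
\]
Let $(\cdot,\cdot)$ denote the mutual energy for the kernel $G_D$. Neither measure charges polar sets. Since $\pi$ is the balayage of Lebesgue measure on $B$, we have $G_D\pi=u$ quasi-everywhere on $K$. Thus~\eqref{eq-delta} gives
\[
(\pi,\pi)=\int u\,d\pi=p,\qquad(\pi,\sigma)=\int u\,d\sigma\gtrsim\sigma(K).
\]
For $z\notin2B$ and $y\in B$, Harnack's inequality gives $G_D(y,z)\lesssim u(z)$. Hence, by Cauchy--Schwarz,
\[
q\le\sigma(K)+Cp\lesssim\sqrt{p\,(\sigma,\sigma)}+p .
\]
As $p\lesssim q$, it remains to show that $(\sigma,\sigma)\lesssim\cE+q$.

Let $\xi,\xi'$ be the hitting points of independent Brownian motions started at $y,y'$. Then
\[
(\sigma,\sigma)\le\iint_{B^2}\E\big[G_D(y,\xi)\,G_D(\xi,\xi')\,G_D(\xi',y')\big]dy\,dy' .
\]
Put $a=|y-y'|$. The event $\{|\xi-\xi'|\ge a/4\}$ contributes $O(\cE)$. On its complement, we may assume by symmetry that $|\xi'-y'|\ge3a/8$, and then $|\xi-y'|\ge a/8$. The last factor is now $O(1/a)$. The average of the middle factor over $\xi'$ is at most $G(\xi,y')\lesssim1/a$. So this event contributes at most $C\iint_{B^2}\delta(y,y)|y-y'|^{-2}dy\,dy'\lesssim q$.
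\end{proof}

\section{The resonance test}

We now prove Theorem~\ref{thm-main}. The symbols $D,K,\delta,\rho$ again denote undilated objects. The functions $q,p,h,\cE,\chi$ keep their meaning from Section~\ref{sec-toolbox}, and we write $q_j$ when the scale matters.

\subsection{The reconstruction map}

Let $\varphi(r):=r^2\log\log(1/r)$ for small $r$, and let $\cH^\varphi$ be the corresponding Hausdorff measure. Ciesielski and Taylor~\cite{CT} proved that there is a constant $c_*$ with $c_*\cH^\varphi(W[0,t])=t$ almost surely. Applying this to all rational time intervals shows that $c_*\cH^\varphi$, restricted to the path, is its occupation measure. The same holds for loops by absolute continuity. For $L\in\cF(D)$ put
\[
\rho_L:=c_*\cH^\varphi(L\cap\cdot).
\]
Two distinct loops of the soup spend zero time on each other, since their traces are Lebesgue null. So for $L=L_\lambda(K)$ we have $\rho_L\ge\rho$, with equality on any open set $O$ such that $\cH^\varphi(K\cap O)=0$.

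Call a ball \emph{rational} if its center and radius are rational.

\begin{definition}
A rational ball $O\Subset D$ \emph{passes the test} for $L\in\cF(D)$ if:
\begin{enumerate}
\item[(T1)] $\rho_L(O)<\infty$.
\item[(T2)] For every rational ball $U\Subset O$ and all large $j$, we have $\rho_L(\overline B(x,2^{-j}))\ge4^{-j}j^{-3/2}$ for all $x\in L\cap U$.
\item[(T3)] For every rational ball $U\Subset O$, every $\psi\in\Psi$ and all large $j$, we have $|Z_j(U,\psi)|\le2^jj^4$. Here $Z_j$ is computed by~\eqref{eq-Z} with $\rho_L$ in place of $\rho$.
\end{enumerate}
We let $\cR(L)$ be the complement in $D$ of the union of the balls that pass the test.
\end{definition}

A rational ball inside a passing ball also passes, so $\cR$ is local. Its measurability is checked in Appendix~\ref{app}. Since there are countably many rational balls, Theorem~\ref{thm-main} follows from the next two statements, in which $L=L_\lambda(K)$.

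\begin{proposition}\label{prop-null}
If $K\cap\overline O=\emptyset$, then $O$ almost surely passes the test.
\end{proposition}

\begin{proposition}\label{prop-alt}
If $\lambda>1$ and $O$ passes the test with positive probability, then $K\cap O=\emptyset$.
\end{proposition}

It suffices to prove both for bounded $D$. Indeed, let $D_n=D\cap B(0,n)$. With probability tending to $1$, every loop that meets $O$ lies in $D_n$. On this event, $L\cap O$ is unchanged when $(D,K)$ is replaced by $(D_n,K\cap D_n)$. From now on $D$ is bounded.

\begin{proof}[Proof of Proposition~\ref{prop-null}]
Only finitely many loops meet both $K$ and $\overline O$, which gives (T1). By L\'evy's modulus of continuity, each of them spends time $\gtrsim4^{-j}/j$ within distance $2^{-j}$ of each of its points. This gives (T2).

The kernel $\delta$ is smooth on $O\times O$. Hence~\eqref{eq-integrable} holds, and $q\lesssim N^{-1}$ and $h\lesssim N^{-2}$ on $NU$. Propositions~\ref{prop-var} and~\ref{prop-mean}(a) give $|\E Z_j|\lesssim N$ and $\Var Z_j\lesssim N^2j^5$. Thus $\P[|Z_j|>Nj^4]\lesssim j^{-3}$, and (T3) follows from the Borel--Cantelli lemma.
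\end{proof}

For the rest of this section, assume that $\lambda>1$ and that $O$ passes the test with positive probability. We first check that Section~\ref{sec-toolbox} applies.

\begin{lemma}
Condition~\eqref{eq-integrable} holds and $\cH^\varphi(K\cap O)=0$. In particular, $\rho_L=\rho$ on $O$.
\end{lemma}
\begin{proof}
Let $U\Subset O$ be a ball. We have $\mu_K[\ell(U)^2]<\infty$. So if $\mu_K[\ell(U)]=\int_U\delta(y,y)\,dy$ were infinite, then $\mu_K[\ell(U)\wedge1]$ would be infinite too. This would give $\rho(U)=\infty$ almost surely, contradicting (T1).

Suppose that $\cH^\varphi(K\cap\overline U)>0$. By Frostman's lemma, there is a nonzero measure $\nu$ on $K\cap\overline U$ with $\nu(B(y,s))\le\varphi(s)$ for all $y$ and all small $s$. Let $s=2^{-k}$. Consider the potential of $\nu|_{B(y,s)}$ for the Green's function of $B(y,2s)$. It is $\lesssim s\log k$ everywhere, and it is $\gtrsim\nu(B(y,s))/s$ at $y$. By optional stopping,
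\[
\P_y\big[|\xi-y|\le2s\big]\gtrsim\frac{\nu(B(y,s))}{s^2\log k}.
\]
By~\eqref{eq-delta}, $\delta(y,y)\gtrsim\sum_{k\ge k_0}2^k\,\P_y[|\xi-y|\le2^{1-k}]$ near $\overline U$, for some $k_0$. Since $\int\nu(B(y,s))\,dy\asymp s^3$, the integral of $\delta(y,y)$ over a small neighborhood of $\overline U$ is $\gtrsim\sum_k1/\log k=\infty$. This contradicts the first paragraph.
\end{proof}

\subsection{A set that passes the test is thin}\label{sec-thick}

\begin{lemma}\label{lem-thin}
For every rational ball $U\Subset O$, we have $Y_j(U)\le2^jj^5$ for all large $j$.
\end{lemma}
\begin{proof}
By (T3), for each $\psi\in\Psi$ the probability that $|Z_j(U,\psi)|\le Nj^4$ stays bounded away from $0$. Chebyshev's inequality and Proposition~\ref{prop-var} give
\begin{equation}\label{eq-nobias}
\Big|\int\chi b_\psi\Big|\lesssim Nj^4+\sqrt{NY_j}.
\end{equation}
Recall from~\eqref{eq-basic} that $\int\chi q/N\lesssim N$. Since $\lambda>1$, Proposition~\ref{prop-mean}(b) and~\eqref{eq-nobias} imply
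\begin{equation}\label{eq-quadratic}
Y_j\lesssim\int\chi h+Nj^4 .
\end{equation}
In particular $Y_j(U)\lesssim4^j$ by~\eqref{eq-basic}, for every rational $U\Subset O$.

\emph{Step 1: choice of scales.} Suppose that $Y_{j_0}>2^{j_0}j_0^5$ for infinitely many $j_0$. For each large such $j_0$, choose $j\ge j_0$ to maximize $5^{-j}Y_j$. This gives an infinite set of scales $j$ with
\[
Y_j\ge Nj^5,\qquad Y_{j+k}\le5^kY_j\quad\text{for all }k\ge0 .
\]
We work along these scales. By~\eqref{eq-nobias},
\begin{equation}\label{eq-small}
\int\chi b_\psi=o(Y_j)\quad\text{for every }\psi\in\Psi,\qquad\int\chi q/N=o(Y_j).
\end{equation}

We claim that
\begin{equation}\label{eq-energy}
\int\chi\,\cE\lesssim Y_j .
\end{equation}
Split the integral defining $\cE(x)$ according to the dyadic size of $|y-y'|$. If $|y-y'|\le2^{-k}$, then the points $z$ with $y,y'\in B(z,2^{-k})$ have volume $\gtrsim8^{-k}$. The dilated diagonal of $\delta$ has integral $4^{-k}q_{j+k}(2^kz)$ over $B(z,2^{-k})$. Therefore
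\[
\cE(x)\lesssim q_j(x)^2+\sum_{k\ge0}2^k\,8^k\,16^{-k}\int_{B(x,2)}q_{j+k}(2^kz)^2\,dz .
\]
Fix a rational ball $U'$ with $U\Subset U'\Subset O$. Integrate in $x$, using $\chi(x)\le\chi(z)+C/N$. We get
\[
\int\chi\,\cE\lesssim\sum_{k\ge0}8^{-k}\big(Y_{j+k}(U)+N^{-1}Y_{j+k}(U')\big)\lesssim Y_j+N,
\]
which proves~\eqref{eq-energy}.

\emph{Step 2: $K$ is visible at these scales.} By~\eqref{eq-quadratic}, Proposition~\ref{prop-mean}(c) and~\eqref{eq-small},
\[
Y_j\lesssim\int\chi h\lesssim\int\chi\min(q,q^2)+o(Y_j).
\]
So there are $c_1,C_2>0$ such that, for large $j$,
\begin{equation}\label{eq-compare}
\int\chi\min(q,q^2)\ge c_1Y_j,\qquad\int\chi(q^2+h)\le C_2Y_j .
\end{equation}
The set $\{q>M\}$ contributes at most $Y_j/M$ to the first integral. By~\eqref{eq-energy}, the set $\{\cE>Mq^2\}$ contributes at most $CY_j/M$. Fix $M$ so large that the remaining set $\{q\le M,\ \cE\le Mq^2\}$ contributes at least $c_1Y_j/2$. On this set, Lemma~\ref{lem-capacity} gives $q\lesssim M^2p$. Hence there is $c_2>0$ with
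\begin{equation}\label{eq-visible}
\int\chi\,p^2\1_{\{q\le M\}}\ge c_2Y_j .
\end{equation}

\emph{Step 3: resonance.} Apply Proposition~\ref{prop-mean}(d) with this $M$ and with $A:=1+C_0C_2/c_2$. By~\eqref{eq-compare} and~\eqref{eq-visible}, the resulting test function satisfies
\[
t^{-1}\int\chi b_\psi\ge(Ac_2-C_0C_2)Y_j-o(Y_j)=c_2Y_j-o(Y_j).
\]
This contradicts~\eqref{eq-small}.
\end{proof}

\subsection{Detection of thin sets}\label{sec-thin}

It remains to show that a nonempty set as thin as Lemma~\ref{lem-thin} allows violates (T2). We use the following bound.

\begin{lemma}\label{lem-cube}
Let $Q$ be a closed dyadic cube of side $s$, and let $F\subset Q$ be compact. Let $n_k$ be the number of dyadic subcubes of $Q$ of side $2^{-k}s$ that meet $F$. For every $m\ge1$,
\[
\mu\big[\,|\ell|\ge s^2,\ \ell\cap F\ne\emptyset\,\big]\le Cm^{-2}\sum_{k=1}^m2^{-k}n_k ,
\]
where $C$ is an absolute constant.
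\end{lemma}
\begin{proof}
By scaling, take $s=1$. A probability measure $\nu$ on $F$ has Newtonian energy at least a constant times
\[
\sum_{k=1}^m2^k\sum_{Q'\text{ of side }2^{-k}}\nu(Q')^2\ \ge\ \sum_{k=1}^m\frac{2^k}{n_k}\ \ge\ \frac{m^2}{\sum_{k=1}^m2^{-k}n_k}.
\]
Thus $\capa(F)\lesssim m^{-2}\sum_k2^{-k}n_k$.

Let $t\ge1$. Given that $W$ hits $F$ by time $t$, its last visit to $F$ occurs before time $Ct$ with probability at least $1/2$. The last-exit formula therefore gives $\int\P_y[W[0,t]\cap F\ne\emptyset]\,dy\lesssim t\capa(F)$. Each half of a bridge has a bounded density with respect to Brownian motion, after reversal for the second half. So the mass in question is $\lesssim\int_1^\infty t^{-5/2}\,t\capa(F)\,dt\lesssim\capa(F)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-alt}]
Suppose that $K\cap O\ne\emptyset$. Choose rational balls $U\Subset U'\Subset U''\Subset O$ with $K\cap U\ne\emptyset$. By (T2), for some $j_0$ the event
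\[
E:=\big\{\rho(\overline B(x,2^{-j}))\ge4^{-j}j^{-3/2}\text{ for all }j\ge j_0\text{ and }x\in K\cap U'\big\}
\]
has positive probability.

\emph{Step 1: covering numbers.} Let $\cQ_j$ be the set of closed dyadic cubes of side $2^{-j}$ that meet $K$, and pick $x_Q\in K\cap Q$ for each of them. Taking expectations on $E$ at scale $j+1$ shows that $q_j\gtrsim j^{-3/2}$ within distance $1/4$ of $N(K\cap U')$. By Lemma~\ref{lem-thin} applied to $U''$,
\begin{equation}\label{eq-cover}
\#\{Q\in\cQ_j:Q\cap K\cap U'\ne\emptyset\}\lesssim2^jj^8 .
\end{equation}
Put $a_j:=2^{-j}\sum_{Q\in\cQ_j}\chi_U(x_Q)$, so that $a_j\lesssim j^8$.

We also have $\liminf a_j>0$. Otherwise $K\cap U$ has zero length and is polar. Only finitely many of the added loops then come near a fixed point $x\in K\cap U$, and none passes through $x$. So $\rho$ almost surely vanishes near $x$, which contradicts $\P[E]>0$.

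Let $m$ be large, and choose $j\ge m$ to maximize $e^{-j/m}a_j$. Then $e^{(j-m)/m}\le a_j/a_m\lesssim j^8$. Hence
\begin{equation}\label{eq-slow}
j\lesssim m\log m,\qquad a_{j+k}\le e^{k/m}a_j\quad\text{for all }k\ge0 .
\end{equation}

\emph{Step 2: a point with few loops.} Put $r:=2^{-j}$ and $z:=m^{7/4}$. For $Q\in\cQ_j$ with $x_Q\in U$, let
\[
\gamma(Q):=\mu\Big[\min\big(1,z|\ell|/r^2\big);\ \ell\cap K\cap\overline B(x_Q,2r)\ne\emptyset\Big].
\]
We have
\[
\min(1,z|\ell|/r^2)\lesssim\sum_{i\ge0}\min(1,z4^{-i})\,\1_{\{|\ell|\ge4^{-i}r^2\}}.
\]
For each $i$, apply Lemma~\ref{lem-cube} to the cubes of $\cQ_{j+i}$ that meet $\overline B(x_Q,2r)$. Then sum over $Q$ with weights $2^{-j}\chi_U(x_Q)$. For given $i$ and $k$, each cube of $\cQ_{j+i+k}$ is counted a bounded number of times, and $\chi_U$ changes by $O(r)$ between this cube and $x_Q$. Using~\eqref{eq-cover} for that error, we obtain
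\[
2^{-j}\sum_{Q}\chi_U(x_Q)\gamma(Q)\lesssim\sum_{i\ge0}\min(1,z4^{-i})\,\frac{2^i}{m^2}\sum_{k=1}^m\big(a_{j+i+k}+r(j+i+k)^8\big).
\]
By~\eqref{eq-slow}, together with $j\ge m$ and $a_j\gtrsim1$, each term of the inner sum is $\lesssim e^{i/m}a_j$. The right side is therefore $\lesssim a_j\sqrt z/m=a_jm^{-1/8}$. So there is a cube $Q$ with $x_Q\in K\cap U$ and $\gamma(Q)\lesssim m^{-1/8}$. Call its point $x_m$.

By Markov's inequality, with probability tending to $1$ as $m\to\infty$, the loops of the soup that meet $K\cap\overline B(x_m,2r)$ have total duration less than $r^2m^{-7/4}$. By~\eqref{eq-slow}, this is less than $r^2j^{-3/2}$ for large $m$.

\emph{Step 3: conclusion.} Let $F_m$ be the event that no loop of diameter greater than $r$ meets $\overline B(x_m,r)$. By scaling, $\inf_m\P[F_m]>0$. On $F_m$, every added loop that meets $\overline B(x_m,r)$ also meets $K\cap\overline B(x_m,2r)$. Step 2 therefore gives $\P[E\cap F_m]\to0$.

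On the other hand, $E$ can be approximated in probability by events depending only on the loops of diameter greater than $\varepsilon$. For fixed $\varepsilon$, the probability that such a loop meets $\overline B(x_m,r)$ tends to $0$. Thus $F_m$ agrees, up to probability $o(1)$, with an event depending only on the other loops. By independence, $\P[E\cap F_m]=\P[E]\,\P[F_m]+o(1)$. This contradicts $\P[E]>0$.
\end{proof}

\section{Failure of reconstruction for $\lambda\le1$}\label{sec-sharp}

Here $D$ is the unit ball. The idea is that a Brownian path and a loop crossing it twice form a figure with three arcs between two points, and the union does not reveal which arc belongs to the path.

Let $\mathsf B_{u,v}$ be the measure $\int_0^\infty p_t(u,v)\,\P^t_{u,v}\,dt$ restricted to paths in $D$. The next lemma is a form of the Palm formula for additive functionals of loops; compare~\cite{LMR}.

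\begin{lemma}\label{lem-palm}
Let $\nu$ be a finite measure with compact support in $D$ and finite Newtonian energy. Let $\Theta_\nu$ be the image of $\iint\nu(du)\nu(dv)\,\mathsf B_{u,v}\otimes\mathsf B_{v,u}$ under concatenation. Then $\Theta_\nu\ll\mu_D$.
\end{lemma}
\begin{proof}
If $\nu$ has a bounded density $f$, the Markov property gives $\Theta_\nu(d\ell)=\ell(f)^2\mu_D(d\ell)$. In general, let $f_n$ be mollifications of $\nu$, and restrict all measures to $\{|\ell|>\varepsilon\}$. The bilinear form $\mu_D[\ell(f)\ell(g);|\ell|>\varepsilon]$ has kernel
\[
\iint_{s+t>\varepsilon}p_s^D(u,v)\,p_t^D(v,u)\,ds\,dt ,
\]
which is continuous off the diagonal and at most $C_\varepsilon G(u,v)$. Since $\nu$ has finite energy, $\ell(f_n)$ converges in $L^2$ to some $A(\ell)$. The measures $\mathsf B_{u,v}$ are weakly continuous off the diagonal. So Fatou's lemma, applied to nonnegative continuous test functions, gives $\Theta_\nu\le A^2\mu_D$ on $\{|\ell|>\varepsilon\}$. Finally let $\varepsilon\to0$.
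\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Suppose that $K_\lambda=R(L_\lambda(K_\lambda))$ almost surely, for a measurable map $R$. Let $\P_v$ now denote the law of $W$ from $v$, stopped on leaving $D$. We identify paths with their traces in $D$ when applying $R$.

For $\P_0$-almost every $W$, the set $R(W)$ is contained in $W$ and meets the sphere $\Sigma:=\{|x|=1/2\}$, because $K_\lambda$ has the corresponding properties. It is also nonpolar: a polar set equals its own decoration, while a Brownian trace in $\R^3$ is nonpolar.

By the Mecke formula~\cite[Theorem 4.1]{LP}, an almost sure property of the soup still holds after adding one loop $\ell$, for $\mu_D$-almost every $\ell$. If $\ell$ hits $K_\lambda$, adding it replaces $L_\lambda(K_\lambda)$ by $L_\lambda(K_\lambda)\cup\ell$. Hence
\begin{equation}\label{eq-mecke}
R(W\cup\ell)=R(W)\quad\text{for }(\P_0\otimes\mu_D)\text{-almost every }(W,\ell)\text{ with }\ell\cap R(W)\ne\emptyset .
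\end{equation}

Consider the measure on five paths
\[
\mathsf M:=\iint_{D^2}du\,dv\ \mathsf B_{0,u}(d\omega_0)\,\mathsf B_{u,v}(d\omega_1)\,\mathsf B_{u,v}(d\omega_2)\,\mathsf B_{v,u}(d\omega_3)\,\P_v(d\omega_4).
\]
Under $du\,dv\,\mathsf B_{0,u}\otimes\mathsf B_{u,v}\otimes\P_v$, the concatenation $W=\omega_0\omega_1\omega_4$ and its two junction times have measure $\P_0(dW)\,ds\,dt$ on $\{s<t\}$. Given $W$, the measure of $(u,v)$ is thus dominated by $\nu\otimes\nu$, where $\nu$ is the occupation measure of $W$. This $\nu$ has finite energy almost surely. Apply Lemma~\ref{lem-palm} to its restrictions to compact subsets of $D$. It follows that the image of $\mathsf M$ under
\[
(\omega_0,\dots,\omega_4)\longmapsto(\omega_0\omega_1\omega_4,\ \omega_2\omega_3)
\]
is absolutely continuous with respect to $\P_0\otimes\mu_D$. The same holds with $\omega_1$ and $\omega_2$ exchanged, since $\mathsf M$ is symmetric in them.

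Put $K^i:=R(\omega_0\omega_i\omega_4)$ for $i=1,2$. By~\eqref{eq-mecke}, $\mathsf M$-almost everywhere on the event that $\omega_3$ meets both $K^1$ and $K^2$,
\[
K^1=R(\omega_0\cup\dots\cup\omega_4)=K^2 .
\]
The sets $K^1,K^2$ are nonpolar and do not depend on $\omega_3$. So this event has positive $\mathsf B_{v,u}$-measure given the other four paths, and $K^1=K^2$ holds $\mathsf M$-almost everywhere. In particular,
\[
K^1\subset\omega_0\cup(\omega_1\cap\omega_2)\cup\omega_4\qquad\mathsf M\text{-almost everywhere}.
\]
With positive $\mathsf M$-measure, $\omega_0$ and $\omega_4$ avoid $\Sigma$, while $\omega_1$ and $\omega_2$ meet $\Sigma$ only in opposite open hemispheres. Then $K^1\cap\Sigma=\emptyset$, a contradiction.
\end{proof}

\appendix
\section{Measurability}\label{app}

\begin{lemma}
The map $\cR:\cF(D)\to\cF(D)$ is measurable.
\end{lemma}
\begin{proof}
Let $F\subset D$ be compact. Since $L\cap F$ is compact and $\varphi$ is continuous, $\cH^\varphi(L\cap F)$ can be computed from finite covers $V_1,\dots,V_n$ in which each $V_i$ is a finite union of rational balls. There are countably many such families. A family covers $L\cap F$ exactly when $L$ avoids the compact set $F\setminus\bigcup_iV_i$. Hence $L\mapsto\rho_L(F)$ is measurable. It follows that (T1) is an event, that $\rho_L|_O$ is a random finite measure on it, and that (T3) is an event.

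The function $x\mapsto\rho_L(\overline B(x,r))$ is upper semicontinuous where these balls lie in $O$ and (T1) holds. So (T2) can be checked on a countable dense subset of $L\cap U$, which can be selected measurably. Finally, $\cR(L)$ avoids a compact set $A$ exactly when $A$ is covered by finitely many passing balls. This is a countable union of events.
\end{proof}

\end{document}
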